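# Sublinear rigidity of quaternionic, octonionic and complex hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Write $|p|$ for the distance from $p$ to a base point $o$. A map $F:Y\to Y'$ is a *sublinear bilipschitz equivalence* (SBE) if
$$\kappa^{-1}d(p,p')-v(|p|\vee|p'|)\le d(Fp,Fp')\le \kappa\, d(p,p')+v(|p|\vee|p'|),\qquad d(q,F(Y))\le v(|q|),$$
where $\kappa\ge1$ and $v\geq 1$ is nondecreasing, $v(r)=o(r)$ and $v(2r)=O(v(r))$. It is an $O(u)$-SBE if $v=O(u)$. Quasi-isometries are the case $u=1$.

Pallier [P3, Question 1.2] asks which compactly generated locally compact groups are SBE to a given symmetric space.

**Previous results.** In rank one, Cornulier [C3] answered this for $\mathbb H^2_{\mathbf R}$. He noted that the case of $\mathbb H^3_{\mathbf R}$ would follow from Cannon's conjecture, a proof of which was recently announced [O].

The main rigidity theorems of [P3], Theorems C and E, determine the *Lie* groups SBE to $\mathbb H^n_{\mathbf R}$ or to $\mathbb H^2_{\mathbf C}$. Section 4.1 of that paper explains why its method stops short of $\mathbb H^m_{\mathbf C}$ for $m\ge3$ and of $\mathbb H^2_{\mathbf H}$.

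Symmetric spaces are classified up to SBE in [P1, GP], and Heintze groups with abelian nilradical in [P2]. Grayevsky [G] proved SBE rigidity for lattices when there are no rank one factors. For quaternionic and octonionic spaces, the rigidity theorem I know of is Pansu's [Pa1], which concerns quasi-isometries only.

**New results.** We extend Pansu's theorem to every sublinear error.

**Theorem 1.** *Let $X=\mathbb H^m_{\mathbf H}$ with $m\geq2$, or $X=\mathbb H^2_{\mathbf O}$. For every SBE $F:X\to X$ with error $v$, there is an isometry $g$ such that $d(Fp,gp)=O(v(|p|))$.*

This answers Pallier's question for these spaces completely, including for finitely generated groups.

**Theorem 2.** *Let $X$ be as in Theorem 1. A compactly generated locally compact group is SBE to $X$ if and only if it acts continuously, properly and cocompactly on $X$ by isometries.*

We also extend [P3, Theorem E] to all dimensions. Let $\delta$ be the derivation of the Heisenberg algebra $\mathfrak{heis}^{2m-1}=\mathbf R^{2m-2}\oplus\mathbf R$ with eigenvalues $1$ and $2$ on the two summands. For nilpotent $\nu\in\mathfrak{sp}(2m-2,\mathbf R)$, put $S_\nu=\mathrm{Heis}^{2m-1}\rtimes_{\delta+\nu}\mathbf R$. Two groups are *commable* if they are joined by a chain of proper homomorphisms with cocompact image, in either direction.

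**Theorem 3.** *Let $m\ge2$ and let $\Gamma$ be a Lie group with finitely many components. The following are equivalent:*

1. *$\Gamma$ is SBE to $\mathbb H^m_{\mathbf C}$;*
2. *$\Gamma$ is $O(\log)$-SBE to $\mathbb H^m_{\mathbf C}$;*
3. *$\Gamma$ is commable to some $S_\nu$.*

*If $\Gamma$ is completely solvable, they are also equivalent to each of:*

4. *$\Gamma$ is isomorphic to some $S_\nu$;*
5. *$\operatorname{Lie}(S_0)$ lies in the Zariski closure of the orbit of the law of $\operatorname{Lie}(\Gamma)$.*

Together with [P3, Theorem C], these results determine the Lie groups with finitely many components that are SBE to any rank one symmetric space. I do not determine the discrete groups SBE to real or complex hyperbolic spaces.

Theorem 3 comes from new invariants. Let $N\rtimes_D\mathbf R$ be a purely real Heintze group: $N$ is simply connected nilpotent and the derivation $D$ has positive eigenvalues. Let $Q=\operatorname{tr}D$, and let $w_k$ be the largest weight of $D$ on $H^k(\mathfrak n,\mathbf R)$.

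**Theorem 4.** *The ratios $w_k/Q$, for $1\le k\le\dim N$, are SBE invariants.*

**Method.** The boundary map of an SBE need not be quasiconformal, so Pansu's differentiation argument does not apply to it directly. We show that it still transports certain closed differential forms. In the quaternionic and octonionic cases these forms obey a quantitative unique continuation principle. This yields a non-squeezing theorem for pairs of balls, from which we deduce that the boundary map is Lipschitz.

The boundary values in §3 adapt Pansu's method for $L^p$-cohomology [Pa2]. Weights of forms are used as by Rumin and by Kleiner–Müller–Xie [KMX]. The selection of scales in §7 is a form of the coarse differentiation of Eskin–Fisher–Whyte.

## 2. Preliminaries on SBEs

We use the following facts.

- An SBE has an inverse up to error $O(v)$. Hyperbolicity is an SBE invariant of compactly generated groups. An SBE between proper geodesic hyperbolic spaces extends, continuously at infinity and functorially, to a homeomorphism of the boundaries [C3].
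- A purely real Heintze group $N\rtimes_D\mathbf R$ is $O(\log)$-SBE to the group obtained by replacing $D$ by its semisimple part [C2].
- A Lie group with finitely many components is commable to a completely solvable group [C1, Lemma 6.7]. If the latter is hyperbolic of dimension at least $2$, it is a purely real Heintze group [CT].

An SBE $F$ between homogeneous negatively curved manifolds is $O(v)$-close to a smooth map with
$$\|D_pF\|=O(v(|p|)).\tag{1}$$
Indeed, take a partition of unity $(\phi_i)$ with bounded gradients and multiplicity, attached to a net $(p_i)$. Send $p$ to the minimum point of $\sum_i\phi_i(p)\,d(\cdot,Fp_i)^2$. The Hessian of this function is at least $2$, so the implicit function theorem gives (1).

The next lemma is essentially in [P1]. Let $\gamma_x$ be the ray from $o$ to $x\in\partial X$, and let $(\cdot|\cdot)$ be the Gromov product at $o$.

**Lemma 5.** *Let $F$ be a self-SBE of a rank one symmetric space $X$, with boundary map $h$. There is $C$ such that, for all $x,y\in\partial X$ and all large $t$, the following hold with $\varrho=|F\gamma_x(t)|$.*

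(a) *$F\gamma_x(t)$ is within $Cv(t)$ of $\gamma_{hx}$.*

(b) *If $(x|y)\ge t$, then $(hx|hy)\ge\varrho-Cv(t)$. If $(x|y)\le t$, then $(hx|hy)\le\varrho+Cv(t)$.*

*Proof.* The Morse lemma, applied after dividing distances by $v(T)$, puts $F\gamma_x[0,T]$ within $Cv(T)$ of the segment $[o,F\gamma_x(T)]$. Hence, for $s\le T$,
$$|F\gamma_x(T)|\ \ge\ (F\gamma_x(s)\,|\,F\gamma_x(T))\ \ge\ |F\gamma_x(s)|-Cv(T).\tag{2}$$
Apply this to consecutive terms of $T,2T,4T,\dots$ and sum in a visual metric. This gives $(F\gamma_x(T)|hx)\ge T/(2\kappa)-C$. Taking $T=8\kappa^2t$ proves (a). The first half of (b) follows by applying (a) to $x$ and $y$.

Now suppose $(x|y)\le t$ and $(hx|hy)\ge\varrho+C'v(t)$. Put $q=\gamma_{hx}(\varrho+C'v(t))$, and let $F'$ be an inverse of $F$. By (a) for $F'$, the point $F'q$ is within $Cv(t)$ of both $\gamma_x$ and $\gamma_y$. It is therefore within $Cv(t)$ of some $\gamma_x(s)$ with $s\le t$. By (2), $|q|\le\varrho+Cv(t)$. For large $t$ the constant $C$ does not depend on $C'$, so this is impossible if $C'>C$. ∎

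## 3. Transporting closed forms

### Weights and symbols

Let $Y=N\rtimes_D\mathbf R$, where $D$ is diagonal with eigenvalues $0<\lambda_1\le\dots\le\lambda_n$. Let $(\theta_i)$ be a corresponding left-invariant coframe on $N$. Give $Y=N\times\mathbf R$ the left-invariant metric
$$dt^2+\sum_i e^{2\lambda_it}\theta_i^2 .$$
It is bilipschitz to a negatively curved one, and its volume element is $e^{Qt}dx\,dt$. We have $\partial Y=N\cup\{\infty\}$, and $(x,t)\to x$ as $t\to+\infty$.

The form $f\,\theta_{i_1}\wedge\dots\wedge\theta_{i_k}$ has *weight* $\lambda_{i_1}+\dots+\lambda_{i_k}$. The exterior derivative on $N$ does not lower weights. Its weight-preserving part is the Lie algebra differential $d_0$, applied pointwise. So a closed $k$-form $\alpha$ of weight $\ge w$ has a *symbol*
$$\sigma(\alpha)(x)\in H^{k,w}(\mathfrak n),$$
the class of its weight $w$ component at $x$. Here $H^{k,w}$ is the weight $w$ part of $H^k$.

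If $\sigma(\alpha)\equiv0$, a right inverse of $d_0$ gives a smooth form $\gamma$ of weight $w$ such that $\alpha-d\gamma$ has weight $>w$. By induction:

> **(E)** If $\sigma(\alpha)\equiv0$ on an open set and $H^{k,j}(\mathfrak n)=0$ for all $j>w$, then $\alpha=d\gamma$ there, with $\gamma$ smooth of weight $\ge w$.

### Collars

Let $Y'$ be a second such space, with data $N',Q',\lambda_1'$. A *collar* is a region $\Omega\times[1,\infty)\subset Y'$ of one of two kinds:

- $\Omega\subset N'$ is bounded and open, and the coordinates are those above;
- $Y'$ is symmetric with $\lambda'_1=1$, $\Omega=\partial Y'$, and the coordinates are polar.

In the second case, a $k$-form has weight $\ge k+j$ when it lies in the $j$-th power of the ideal generated by the annihilator of the horizontal distribution. This agrees with the definition on $N'$ and is invariant under isometries.

Let $\pi$ be the projection of the collar to $\Omega$. In both cases $|(x,t)|=t+O(1)$, and the $1$-neighbourhood of $\Omega\times[1,T]$ has volume $O(e^{Q'T})$. Moreover $|\pi^*\alpha|(x,t)\le Ce^{-wt}|\alpha(x)|$ if $\alpha$ has weight $\ge w$.

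Let $F:Y\to Y'$ be a smooth SBE satisfying (1), with boundary map $h$. Since $h$ is a homeomorphism of spheres, $\dim Y=\dim Y'$ and the proper map $F$ has degree $\pm1$.

**Lemma 6.** *Suppose $pw>Q'$, and $|\omega'|\le Ae^{-wt}$ on a subset $Z$ of the collar. Then $\|F^*\omega'\|_{L^p(F^{-1}Z)}\le CA$, with $C$ independent of $\omega'$ and $Z$.*

*Proof.* Cover the collar by unit balls centred on a separated net. There are $O(e^{Q't})$ centres with height in $[t,t+1]$. The preimage of such a ball has diameter $O(v(t))$, hence volume $e^{o(t)}$. On this preimage $\|DF\|=O(v(t))$. So the $p$-th power of the norm is at most $CA^p\sum_{t\in\mathbf N}e^{(Q'-pw)t+o(t)}$. ∎

### The transfer operator

Fix $k\geq1$, $w$, and $1<p<\infty$ such that
$$w-\lambda_1'<Q'/p<w,\qquad Q/p\text{ is not a weight of }\textstyle\bigwedge\mathfrak n^*.$$
Fix bounded open sets $U_0\Subset U\subset N$ with $h(\overline U)\subset\Omega$. For any sufficiently large $t_0$, the map $\Phi=\pi\circ F$ is defined on $\overline U\times[t_0,\infty)$. Also $\Phi(\cdot,t)\to h$ uniformly as $t\to\infty$.

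Let $\alpha$ be a bounded smooth closed $k$-form of weight $\ge w$ on $\Omega$. By Lemma 6, $\omega=\Phi^*\alpha$ is in $L^p$. For $\chi\in C_c^\infty(N)$ supported near the identity, average over left translations:
$$\omega_\chi=\int_N\chi(g)\,L_g^*\omega\,dg=a_t+dt\wedge b_t\qquad\text{on }U_0\times[t_0,\infty).$$
Let $a_t^j,b_t^j$ be the components of weight $j$. Convolution maps $L^p(U)$ boundedly to $C^l(\overline{U_0})$, so for every $l$,
$$e^{(Q/p-j)t}\big(\|a^j_t\|_{C^l}+\|b^j_t\|_{C^l}\big)\in L^p(dt).\tag{3}$$
Use the superscripts $-$ and $+$ for the parts of weight below and above $Q/p$. Define
$$T_\chi\alpha=a_{t_0}+d_N\int_{t_0}^\infty b_t^-\,dt .$$
The integral converges in every $C^l$, by (3) and Hölder's inequality.

**Proposition 7.** *The form $T_\chi\alpha$ is smooth, closed, of weight $>Q/p$, and linear in $\alpha$. Moreover:*

(a) *For compact $A\subset U_0$, there is $C$ independent of $\alpha$ such that*
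$$\sup_A|T_\chi\alpha|\le C\sup\big\{|\alpha(y)|:\ y\in\Phi\big((\operatorname{supp}\chi\cdot A)\times[t_0,\infty)\big)\big\}.$$

(b) *Let $B\subset U_0$ be open, and suppose $\sigma(\alpha)$ is nonzero at some point of $h(B)\cap N'$. Then, for some $\chi$ of arbitrarily small support, $T_\chi\alpha|_B$ is not the differential of a smooth form of weight $>Q/p$.*

*Proof.* Put $\beta=T_\chi\alpha$ and
$$c_t=\int_{t_0}^tb_s^+\,ds-\int_t^\infty b_s^-\,ds.$$
Since $\omega_\chi$ is closed, $d_Na_t=0$ and $\partial_ta_t=d_Nb_t$. Thus $\beta$ is closed and $a_t=\beta+d_Nc_t$. In other words,
$$\omega_\chi=\beta+dc.\tag{4}$$
As $d_N$ does not lower weights, $\beta^-=a_t^-+\big(d_N\int_t^\infty b_s^-ds\big)^-$. By (3), the right side tends to zero along a sequence $t\to\infty$. Hence $\beta^-=0$.

Part (a) follows from Lemma 6 and the same convolution and Hölder estimates, applied over $\operatorname{supp}\chi\cdot A$.

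For (b), let $y\in h(B)\cap N'$ be a point where $\sigma(\alpha)\neq0$. Poincaré duality for $\mathfrak n'$ gives a closed left-invariant $(n-k)$-form $\zeta_0$ of weight $Q'-w$ with $\alpha\wedge\zeta_0\ne0$ at $y$. Multiply it by a bump function to obtain $\zeta$, compactly supported in $h(B)\cap N'$, with $\int\alpha\wedge\zeta\neq0$. Then $d\zeta$ has weight at least $Q'-w+\lambda'_1>Q'/q$, where $1/p+1/q=1$.

Let $\psi(t)$ equal $0$ for $t\le T$ and $1$ for $t\ge T+1$. Set $\eta'=d(\psi\,\pi^*\zeta)$ and $\eta=F^*\eta'$. The form $\eta$ is closed, and it is in $L^q$ by Lemma 6. For large $T$, continuity at infinity shows that $F^{-1}(\operatorname{supp}\eta')\subset B_1\times[t_0+1,\infty)$ for a compact set $B_1\subset B$. Since $F$ has degree $\pm1$,
$$\int\omega\wedge\eta=\pm\int\pi^*\alpha\wedge\eta'=\pm\int\alpha\wedge\zeta\ne0.$$
Consequently $\int\omega_\chi\wedge\eta\ne0$ for $\chi$ far enough along an approximate identity.

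Suppose $\beta=d\gamma$ on $B$, with $\gamma$ of weight $>Q/p$. Then $\gamma\in L^p(B_1\times[t_0,\infty))$. Also $c\in L^p$, because $e^{(Q/p-j)t}\|c^j_t\|_{C^0}$ is bounded by the convolution of the function in (3) with $e^{-|Q/p-j||t|}$. By (4), $\omega_\chi=d(\gamma+c)$. Stokes' theorem, with a cutoff in $t$ moving to infinity, now gives $\int\omega_\chi\wedge\eta=0$. This is a contradiction. ∎

## 4. Proofs of Theorems 4 and 3

*Proof of Theorem 4.* By [C2] we may assume that both derivations are diagonal. Suppose $F:Y\to Y'$ is an SBE and $w_k/Q<w_k'/Q'$. Apply §3 with $w=w'_k$, choosing $1/p$ slightly below $w'_k/Q'$ so that $Q/p>w_k$. Take for $\alpha$ a left-invariant form representing a nonzero class in $H^{k,w}(\mathfrak n')$. By (E), every closed $k$-form of weight $>Q/p$ on an open subset of $N$ has a primitive of weight $>Q/p$. This contradicts Proposition 7(b). Exchanging $Y$ and $Y'$ finishes the proof. ∎

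Normalize $\lambda_1=1$ and assume $n\geq2$. Poincaré duality gives $w_{n-1}=Q-1$. Hence $Q$ and all the $w_k$ are SBE invariants.

For example, $\mathbf R^3$ and $\mathrm{Heis}^3$ with eigenvalues $(1,\lambda,1+\lambda)$ have $w_1=1+\lambda$ and $w_1=\lambda$ respectively. This separates the pair left open in [P3, Table 2].

*Proof of Theorem 3.* The group $S_0$ acts simply transitively on $\mathbb H^m_{\mathbf C}$. So (4)⇒(3)⇒(2)⇒(1) follows from [C2].

Assume (1). By §2 we may replace $\Gamma$ by a commable purely real Heintze group $N\rtimes_D\mathbf R$. No replacement is needed if $\Gamma$ is completely solvable. Normalize $\lambda_1=1$. Then $n=2m-1$ and $Q=2m$.

For $\mathfrak{heis}^{2m-1}$ we have $w_k=k$ when $k\le m-1$. Indeed, wedging with the symplectic form on $\mathbf R^{2m-2}$ is injective in degrees $\le m-2$, so closed invariant forms of degree $\le m-1$ do not involve the contact form. By Theorem 4, $\mathfrak n$ also has $w_k=k$ for $k\le m-1$.

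Since $w_1=1$, the algebra $\mathfrak n$ is generated in weight $1$. Since $Q=n+1$, it follows that
$$\mathfrak n=\mathfrak{heis}^{2l+1}\times\mathbf R^{2(m-1-l)},\qquad 1\le l\le m-1,$$
with the second factor in weight $1$. Let $\theta$ be the contact form of the first factor, with $d\theta=\sum_{i\le l}dx_i\wedge dy_i$. The form $\theta\wedge dx_1\wedge\dots\wedge dx_l$ is closed. Its class is nonzero, because differentials of invariant forms do not involve $\theta$. Thus $w_{l+1}\ge l+2$, which forces $l=m-1$.

The semisimple part of $D$ is therefore $\delta$. Its nilpotent part commutes with $\delta$ and vanishes on the centre, so it lies in $\mathfrak{sp}(2m-2,\mathbf R)$. This proves (3), and (4) in the completely solvable case.

By the Jacobson–Morozov theorem, the conjugates of a nilpotent $\nu$ accumulate at $0$. So (4) implies (5).

Finally assume (5), and put $\mathfrak g=\operatorname{Lie}(\Gamma)$. Isomorphism-invariant Zariski open conditions pass from $\operatorname{Lie}(S_0)$ to $\mathfrak g$. Hence $\mathfrak n=[\mathfrak g,\mathfrak g]$ has codimension one, and some $\xi\in\mathfrak g^*$ makes the $2$-form $\xi([\cdot,\cdot])$ nondegenerate. Write $\mathfrak g=\mathfrak n\rtimes_D\mathbf R$, and let $\lambda_i$ be the eigenvalues of $D$.

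Every adjoint operator of $\mathfrak g$ has characteristic polynomial $z\prod_i(z-c\lambda_i)$ for some $c$. As $c$ ranges over $\mathbf C$, these polynomials form a Zariski closed set. So the adjoint operators of $\operatorname{Lie}(S_0)$ have characteristic polynomials of the same form. After scaling, $D$ therefore has spectrum $(1,\dots,1,2)$.

The bracket of $\mathfrak n$ is then given by one alternating form on the generalized $1$-eigenspace. This form is nondegenerate, because $\xi([\cdot,\cdot])$ has rank $2m-2$ on the hyperplane $\mathfrak n$. This gives (4). ∎

## 5. Unique continuation

From now on $X$ is as in Theorem 1, with curvature in $[-4,-1]$. Write $G=\operatorname{Isom}(X)$ and $S=\partial X=N\cup\{\infty\}$. The algebra $\mathfrak n=V_1\oplus V_2$ has weights $1$ and $2$, with dilations $\delta_r$. A compact group $M$ acts on $X$ by isometries fixing $0$ and $\infty$, and on $N$ by graded automorphisms. We fix $k$ and $w$ as follows.

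| $X$ | $n$ | $Q$ | $M$ | $k$ | $w$ |
|---|---|---|---|---|---|
| $\mathbb H^m_{\mathbf H}$ | $4m-1$ | $4m+2$ | $\mathrm{Sp}(1)\times\mathrm{Sp}(m-1)$ | $m$ | $m+1$ |
| $\mathbb H^2_{\mathbf O}$ | $15$ | $22$ | $\mathrm{Spin}(7)$ | $4$ | $6$ |

The stabilizer in $M$ of a vector of $V_2$ contains $\mathrm{Sp}(m-1)$, respectively $\mathrm{Spin}(6)=\mathrm{SU}(4)$. It is therefore transitive on the spheres of $V_1$.

On $N$ we use the $M$-invariant Carnot–Carathéodory distance $d$, and write $|x|=d(0,x)$. On compact sets it is comparable to the visual distance $e^{-(x|y)}$.

**Lemma 8.** *The space $W=H^{k,w}(\mathfrak n)$ is a nonzero, absolutely irreducible $M$-module, and $H^{k,j}(\mathfrak n)=0$ for $j>w$. For every nonzero real $\xi\in V_1^*$, the map $\xi\wedge:W\to H^{k+1,w+1}(\mathfrak n)$ is injective.*

*Proof.* We use Kostant's theorem [K]. Let $\rho$ be the half sum of the positive roots of $\operatorname{Lie}(G)\otimes\mathbf C$. The irreducible summands of $H^*(\mathfrak n,\mathbf C)$ are indexed by the $M$-dominant elements $\mu$ of the Weyl orbit of $\rho$. The summand indexed by $\mu$ has highest weight $\mu-\rho$. Its highest vector is the wedge of the dual root vectors over the set $\Phi_\mu$ of roots of $\mathfrak n$ that pair negatively with $\mu$. In particular, weight minus degree equals the number of roots of $V_2$ in $\Phi_\mu$.

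**Quaternionic case.** Here $\rho=(m+1,m,\dots,1)$, and the roots of $V_2$ are $2e_1,\ e_1+e_2,\ 2e_2$. The elements $\mu$ are the signed permutations $(a,b\,|\,c_1,\dots,c_{m-1})$ of $\rho$ with $a>b$ and $c_1>\dots>c_{m-1}>0$. The weight is $2m+1-a-b$.

If two or three roots of $V_2$ lie in $\Phi_\mu$, the degree is at least $2m$. So the only summand of degree $m$ and weight $>m$ is
$$\mu=(m+1,-1\,|\,m,\dots,2),\qquad W_{\mathbf C}=S^{m+1}\mathbf C^2\otimes \mathsf E_{(1,\dots,1)}.$$
Here $\mathsf E_\lambda$ is the $\mathrm{Sp}(m-1)$-module of highest weight $\lambda$.

Exchanging the first and third entries of $\mu$ gives $\mu'$ with $\Phi_{\mu'}=\Phi_\mu\cup\{e_1-e_3\}$. Its summand is
$$W'=S^m\mathbf C^2\otimes\mathsf E_{(2,1,\dots,1)}\subset H^{k+1,w+1}(\mathfrak n,\mathbf C).$$
By the description of highest vectors, the $W'$-component of the product $V_1^*\otimes W\to H^{k+1,w+1}$ is nonzero.

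Now $V_1^*\otimes\mathbf C=\mathbf C^2\otimes\mathsf E$, where $\mathsf E$ is the standard module. A nonzero real $\xi$ equals $z_0\otimes u_0+z_1\otimes u_1$ with $u_0,u_1$ linearly independent, because the real structure is the tensor product of two quaternionic structures.

By Borel–Weil, view $f\in W_{\mathbf C}$ as a homogeneous polynomial in $z_0,z_1$ whose coefficients are sections of a line bundle on the flag variety of $\mathrm{Sp}(m-1)$. The module $W'$ occurs once in $V_1^*\otimes W_{\mathbf C}$. So the $W'$-component of $\xi\wedge f$ is a nonzero multiple of $u_0\,\partial_1f-u_1\,\partial_0f$.

Suppose this vanishes. The common zero set of $u_0,u_1$ has codimension at least two. Hence $g=\partial_0f/u_0=\partial_1f/u_1$ has holomorphic coefficients, in the line bundle of weight $(0,1,\dots,1)$. If $m\ge3$, this weight is not dominant, so $g=0$. If $m=2$, then $g$ is a scalar quadratic form with $u_0\partial_1g=u_1\partial_0g$, so again $g=0$. Thus $f=0$.

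**Octonionic case.** Here $\rho=\frac12(11,5,3,1)$. The roots of $V_1$ are $\frac12(1,\pm1,\pm1,\pm1)$, and those of $V_2$ are $e_1$ and $e_1\pm e_i$. The elements $\mu$ are $\frac12(a\,|\,b_1,b_2,b_3)$, where $b_1>b_2>b_3>0$ and $\{|a|,b_1,b_2,b_3\}$ is one of
$$\{11,5,3,1\},\qquad\{9,7,5,1\},\qquad\{10,6,4,2\}.$$
The weight is $11-a$. The degree is $11-a-\#\{i:b_i>a\}$ if $a>0$, and is at least $8$ if $a<0$. So degree $4$ occurs only for $\frac12(6|10,4,2)$, of weight $5$, and for $\mu=\frac12(5|9,7,1)$, of weight $6$.

Thus $W$ has highest weight $(2,2,0)$. It is the module of Weyl tensors in dimension $7$. For $\mu'=\frac12(4|10,6,2)$ we have $\Phi_{\mu'}=\Phi_\mu\cup\{\frac12(1,-1,1,-1)\}$. As before, the product is therefore nonzero on the middle summand of
$$V_1^*\otimes W=(\tfrac52,\tfrac52,\tfrac12)\oplus(\tfrac52,\tfrac32,\tfrac12)\oplus(\tfrac32,\tfrac32,\tfrac12).$$
It suffices to show that $\xi\otimes f$ has a nonzero middle component for all real unit vectors $\xi$ and $f$.

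Let $(Y_a)$ be an orthonormal basis of $\mathfrak{so}(7)$, normalized so that long roots have squared length $2$. The Casimir operator $-\sum Y_a^2$ equals $21/4$ on $V_1^*$ and $24$ on $W$. On the three summands it equals $133/4$, $105/4$ and $69/4$. Hence $\Theta=-\sum Y_a\otimes Y_a$ has eigenvalues $2$, $-3/2$ and $-6$ on them.

If the middle component vanishes, then $(\Theta^2+4\Theta-12)(\xi\otimes f)=0$. Skew-symmetry of the $Y_a$ gives $\langle\Theta(\xi\otimes f),\xi\otimes f\rangle=0$. So $|\Theta(\xi\otimes f)|^2=12$.

On the other hand, the stabilizer of $\xi$ is $G_2$, and $\mathfrak g_2^\perp$ is irreducible of dimension $7$. Therefore $\langle Y\xi,Y'\xi\rangle=\frac34\langle Y,Y'\rangle$ for $Y,Y'\in\mathfrak g_2^\perp$, and
$$|\Theta(\xi\otimes f)|^2=\tfrac34\big(24-\langle\mathrm{Cas}_{G_2}f,f\rangle\big).$$
We would get $\langle\mathrm{Cas}_{G_2}f,f\rangle=8$. But under $G_2$ the module $W$ is the sum of irreducible modules of dimensions $27$, $64$ and $77$, the last with highest weight twice the highest root [CI]. Their Casimir eigenvalues are $28/3$, $14$ and $20$. All exceed $8$, a contradiction. ∎

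The group $M$ acts on $W$-valued functions by $(g\cdot\sigma)(x)=g\,\sigma(g^{-1}x)$. Let $\Pi$ be the projection onto the isotypic component of type $W$, given by integration against the character. It is bounded for the sup norm on every $M$-invariant set, and $(\Pi\sigma)(0)=\sigma(0)$.

**Lemma 9.** *Let $V=B(0,R)\smallsetminus\exp V_2$. Let $E\subset V$ be open and nonempty, and let $A\subset V$ be compact. There are $C$ and $\vartheta\in(0,1)$ with the following property. For every smooth closed $k$-form $\beta$ of weight $\ge w$ on $B(0,R)$, the function $f=\Pi\sigma(\beta)$ is real analytic on $V$, and*
$$\sup_A|f|\le C\,(\sup_E|f|)^{\vartheta}\,(\sup_V|f|)^{1-\vartheta}.$$

*Proof.* Let $(X_i)$ be an orthonormal basis of $V_1$, with dual basis $(\xi_i)$. The weight $w+1$ part of the equation $d\beta=0$ says that
$$\mathcal D\sigma(\beta):=\sum_i\xi_i\wedge X_i\sigma(\beta)=0\quad\text{in }H^{k+1,w+1}(\mathfrak n).$$
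This equation is $M$-invariant, so $\mathcal Df=0$. Also $\mathrm{Cas}_Mf=c_Wf$, where $c_W$ is the Casimir eigenvalue of $W$. So $f$ is annihilated by
$$P=\mathcal D^*\mathcal D+\mathrm{Cas}_M-c_W,$$
a second order system with polynomial coefficients.

We claim that $P$ is elliptic on $V$. The principal symbols of $\mathcal D^*\mathcal D$ and $\mathrm{Cas}_M$ are nonnegative. By Lemma 8, the first is positive definite at every covector with nonzero horizontal part. The second is positive definite at every covector that does not annihilate the $M$-orbit.

Consider a point $(x,z)\in V_1\oplus V_2$ with $x\ne0$. A nonzero covector with zero horizontal part has the form $\langle\tau,dz-\frac12[x,dx]\rangle$ with $0\ne\tau\in V_2$. If $Y\in\operatorname{Lie}(M)$ satisfies $Y\tau=0$, this covector takes the value $-\frac12\langle\tau,[x,Yx]\rangle$ on the corresponding vector field. Such vectors $Yx$ fill $x^\perp$, and $[x,x^\perp]=V_2$. So some value is nonzero, which proves the claim.

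By the interior analyticity estimates for elliptic systems [MN], solutions of $Pf=0$ satisfy $|\partial^\gamma f|\le C^{|\gamma|+1}\gamma!\,\sup_V|f|$ on each compact subset of $V$. They therefore extend holomorphically to a fixed complex neighbourhood of that subset, with bound $C\sup_V|f|$. The set $V$ is connected, since $\exp V_2$ has codimension at least $4$. The two-constants theorem, applied along a chain of balls from $E$ to $A$, gives the inequality. ∎

## 6. Non-squeezing

Let $\mathcal Z$ be the $G$-invariant space of smooth closed $k$-forms of weight $\ge w$ on $S$. For $s>0$, put
$$E^0_s=\{|x|<2^{-s/2}\},\qquad E_s^\infty=\{|x|>2^{s/2}\}\cup\{\infty\}.$$

**Lemma 10.** *There is $\alpha\in\mathcal Z$ whose symbol is nonzero on a dense subset of $N$, and which has the following property. There are $C_0\geq1$ and decompositions $\alpha=\alpha_\ell^0+\alpha_\ell^\infty$ in $\mathcal Z$, for $\ell\ge1$, such that for $i\in\{0,\infty\}$:*

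- *$\sup_S|\alpha^i_\ell|\le C_0^\ell$;*
- *for every $\varepsilon>0$ there is $s$ such that $\sup_{E^i_s}|\alpha_\ell^i|\le\varepsilon^\ell$ for all large $\ell$.*

*Proof.* The geodesic inversion exchanging $0$ and $\infty$ gives an analytic chart at $\infty$ in which $\delta_r$ acts as $\delta_{1/r}$. So a smooth $j$-form $\psi$ on $S$ satisfies $\delta_r^*\psi=O(r^{-j})$ on $\{1\le|x|\le2\}$ as $r\to\infty$.

Let $\alpha_*$ be a closed left-invariant form of weight $w$ representing a nonzero element of $W$. Then $\delta_r^*\alpha_*=r^w\alpha_*$. The table shows that $w<n-k-1$. Summing over dyadic annuli, we see that $\alpha_*$ is an $L^1$ form on $S$.

It is also closed as a current. Indeed, cut off a test form of degree $n-k-1$ at $|x|\approx r$. The resulting error term is $O(r^{w-(n-k-1)})$, which tends to $0$.

Average $\alpha_*$ over the compact stabilizer $G_o$ of $o$, against an approximate identity made of matrix coefficients. This produces real analytic elements of $\mathcal Z$ converging to $\alpha_*$ in $L^1$. One of them, $\alpha$, has a symbol that is not identically zero. By analyticity, the symbol is nonzero on a dense set.

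Let $P_\ell$ be the polynomial of degree $<2\ell$ such that
$$P_\ell(e^{j/\ell})=0,\qquad P_\ell(e^{-j/\ell})=1\qquad(1\le j\le\ell).$$
In Lagrange's formula, the absolute values of the coefficients of each numerator sum to at most $(1+e)^{2\ell}$. Each denominator has absolute value at least $(e\ell)^{1-2\ell}(\ell!)^2/\ell\ge e^{-4\ell}$. So the absolute values of the coefficients of $P_\ell$ sum to at most $C^\ell$. Put
$$\alpha^0_\ell=P_\ell(\delta^*_{e^{1/\ell}})\,\alpha,\qquad\alpha_\ell^\infty=\alpha-\alpha_\ell^0.$$
Only dilations with ratio in $[1,e^2]$ occur. Hence both forms are bounded by $C_0^\ell$ on $S$, and also on fixed complex neighbourhoods of $0$ and $\infty$.

Expand $\alpha$ at $0$ into terms that are homogeneous under the dilations. Their degrees $j$ are positive integers, and $\delta^*_{e^{1/\ell}}$ multiplies the term of degree $j$ by $e^{j/\ell}$. In the chart at $\infty$ the multiplier is $e^{-j/\ell}$. Thus $\alpha^i_\ell$ has no terms of degree $\le\ell$ at $i$. Its coefficients therefore vanish at $i$ to ordinary order at least $(\ell-Q)/2$. The Schwarz lemma gives the second assertion. ∎

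Let $\mathcal H$ be the group of boundary maps of all self-SBEs of $X$. It contains $G$. Write $s\to s'$ if some $h\in\mathcal H$ satisfies $h(E^i_s)\subset E^i_{s'}$ for both $i=0$ and $i=\infty$. This relation is transitive.

**Proposition 11.** *For every $s>0$, the set $\{s':s\to s'\}$ is bounded.*

*Proof.* Put $R=2^{s/2}$ and
$$A_0=\{|x|\le1/(2R)\},\qquad A_\infty=\{2R\le|x|\le3R\},\qquad V=B(0,4R)\smallsetminus\exp V_2.$$
Fix a closed ball $A\subset V$. Let $\vartheta$ be an exponent in Lemma 9 that works for both sets $E=V\cap\operatorname{int}A_i$. Choose $\varepsilon$ with $\varepsilon^\vartheta C_0^{1-\vartheta}<1$, and let $s'$ be given by Lemma 10 for this $\varepsilon$. It suffices to show that $s\to s'$ fails.

Suppose that $h\in\mathcal H$ realizes $s\to s'$. Apply §3 to a smooth SBE inducing $h$, with the polar collar $\Omega=S$, with $U_0=B(0,5R)$, and with $w-1<Q/p<w$. Choose $t_0$ so large that, for all $t\ge t_0$, the map $\Phi(\cdot,t)$ sends a fixed neighbourhood of $A_i$ into $E^i_{s'}$. The forms $T_\chi\alpha$ have weight $\geq w$.

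Apply Proposition 7(b) to a tiny ball about $0$. By (E) and Lemma 8, there is $\chi$ of arbitrarily small support such that $\sigma(T_\chi\alpha)(x)\ne0$ at a point $x$ arbitrarily close to $0$. Replacing $\chi(g)$ by $\chi(gx^{-1})$ replaces $T_\chi\alpha$ by $L_x^*T_\chi\alpha$. So we may fix $\chi$ of small support with
$$\sigma(T_\chi\alpha)(0)\ne0.$$

Put $f=\Pi\sigma(T_\chi\alpha)$ and $f^i_\ell=\Pi\sigma(T_\chi\alpha^i_\ell)$, so that $f=f_\ell^0+f_\ell^\infty$. Proposition 7(a) and Lemma 10 give
$$\sup_V|f^i_\ell|\le CC_0^\ell,\qquad\sup_{A_i}|f_\ell^i|\le C\varepsilon^\ell .$$
The constant $C$ depends on the SBE and on $\chi$, but not on $\ell$. By Lemma 9,
$$\sup_A|f|\le C'(\varepsilon^\vartheta C_0^{1-\vartheta})^\ell\longrightarrow0.$$
So $f$ vanishes on $A$, hence on $V$ by analyticity, hence at $0$ by continuity. But $f(0)=\sigma(T_\chi\alpha)(0)\ne0$. ∎

**Corollary 12.** *Let $(Z_1,Z_2)$ and $(Z_1',Z_2')$ be pairs of disjoint compact subsets of $N$. There is $\Lambda$ such that the following statement fails for infinitely many positive integers $K$:*

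> $(*_K)$ *There are $h\in\mathcal H$ and balls $B_i\subset Z_i$, $B_i'\subset Z_i'$, of radii $r_i$, $r_i'$, such that $h(B_i)\subset B_i'$ for $i=1,2$, and*
> $$r_1r_2\ge\Lambda2^{-K},\qquad r_1'r_2'\le2^{-K}.$$

*Proof.* The group $G$ is doubly transitive on $S$. So the centres of $B_1,B_2$ can be sent to $0,\infty$ by an element $g$ of a fixed compact subset of $G$. Such elements are uniformly bilipschitz for the visual distance. Therefore
$$B(0,r_1/C)\subset gB_1\subset B(0,Cr_1),\qquad\{|x|>C/r_2\}\subset gB_2\subset\{|x|>1/(Cr_2)\},$$
where the last three sets include $\infty$. The same holds for $B_1',B_2'$.

Choose an integer $c$ with $2^c\ge C^2$, and put $\Lambda=2^{2c+1}$. After composing with dilations, $(*_K)$ implies $K-c-1\to K-c$. If this held for all large $K$, transitivity would contradict Proposition 11. ∎

## 7. Proofs of Theorems 1 and 2

We use two theorems of Pansu [Pa1].

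- A Lipschitz map from an open subset of $N$ to $N$ has, almost everywhere, a differential that is a graded endomorphism. The map is locally constant if this differential is trivial almost everywhere.
- Every quasiconformal homeomorphism of $S$, in particular every bilipschitz one, belongs to $G$.

**Lemma 13.** *If a nontrivial graded endomorphism $L$ of $N$ is a locally uniform limit of elements of $\mathcal H$, then $L$ is an automorphism.*

*Proof.* Suppose not. Then $L$ has a nonzero kernel in $V_1$. Consider the pairs $(\varphi,y)$ such that:

- $y\in N\smallsetminus\{0\}$, and $\varphi$ is a smooth map from a neighbourhood of $\{0,y\}$ to $N$ that sends horizontal vectors to horizontal vectors;
- $\varphi(0)=0\ne\varphi(y)$;
- $\varphi$ is a uniform limit of elements of $\mathcal H$.

The map $L$ provides such a pair. Choose one for which $D_0\varphi|_{V_1}$ has minimal rank.

Suppose this rank is positive. Choose $g\in M$ moving a nonzero vector of $D_0\varphi(V_1)$ into $\ker L$. The horospherical subgroup of $G$ fixing $0$ is transitive on $S\smallsetminus\{0\}$ and acts trivially on the horizontal space at $0$. Choose $u$ in it with $ug\varphi(y)\in N\smallsetminus\ker L$. Then $(L\circ u\circ g\circ\varphi,\,y)$ is a pair of smaller rank. So the minimal rank is zero.

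It follows that $\varphi(\overline B(0,r))\subset B(0,o(r))$ as $r\to0$. Fix small balls $B_2\ni y$ and $B_2'\ni\varphi(y)$, of radii $r_2,r_2'$, with $\varphi(\overline{B_2})\subset B_2'$. Given $\Lambda$, put
$$B_1=B(0,\Lambda2^{-K}/r_2),\qquad B_1'=B(0,2^{-K}/r_2').$$
For every large $K$ we have $\varphi(\overline{B_1})\subset B_1'$. An element of $\mathcal H$ close enough to $\varphi$ then satisfies $(*_K)$. This contradicts Corollary 12. ∎

**Lemma 14.** *There is an integer $J\geq1$ with the following property. Suppose that $h\in\mathcal H$ fixes $0$ and $\infty$, that $\max_{|x|\le1}|hx|\ge1$, and that*
$$d(hx,hy)\le8\cdot2^{-J}\quad\text{whenever }x,y\in\overline B(0,2)\text{ and }d(x,y)\le2^{-J}.$$
*Then $h(B(0,1))$ contains a ball of radius $1/J$.*

*Proof.* Otherwise there is a counterexample $h_J$ for every $J$. Subdividing geodesics gives $d(h_Jx,h_Jy)\le8d(x,y)+8\cdot2^{-J}$ on $\overline B(0,1)$. So a subsequence converges uniformly there to a nonconstant Lipschitz map $\varphi$.

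At some $x\in B(0,1)$, the map $\varphi$ has a nontrivial Pansu differential $L$. Since $\mathcal H$ contains the translations and dilations, a diagonal argument shows that $L$ is a locally uniform limit of elements of $\mathcal H$. By Lemma 13, $L$ is an automorphism.

For small $r$, it follows that $\varphi(\partial B(x,r))$ avoids $\varphi(x)$, and that $\varphi|_{B(x,r)}$ has degree $\pm1$ over a neighbourhood of $\varphi(x)$. By stability of the degree, $h_J(B(x,r))$ contains a fixed ball for all large $J$ in the subsequence. This is a contradiction. ∎

**Proposition 15.** *Every $h\in\mathcal H$ is Lipschitz for the visual distance.*

*Proof.* After composing with isometries, it suffices to assume $h(\infty)=\infty$ and to prove that $h$ is Lipschitz near a given point $x_1\in N$. Choose $x_2$ with $d(x_1,x_2)=10$. For $i=1,2$, put $\phi_i(x)=\max(0,1-d(x,x_i))$ and
$$A_i(j)=2^j\max\{\phi_i(x)\,d(hx,hy):\ d(x,y)\le2^{-j}\}.$$
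It suffices to show that $A_1$ is bounded. Suppose it is not.

*Step 1: almost monotonicity.* Subdividing a geodesic of length $1/2$ issuing from $x_i$ shows that $A_i(j)\ge c$ for some $c>0$ and all $j\geq 1$.

If $(x,y)$ realizes $A_i(j)$, then $2^j\phi_i(x)\ge c/d(hx,hy)$. This tends to infinity with $j$, by uniform continuity. So there is $j_0$ such that, for $j\ge j_0$,
$$\phi_i\ge\phi_i(x)/2\quad\text{on }\overline B(x,2\cdot2^{-j}).\tag{5}$$
Subdividing a geodesic from $x$ to $y$ now gives
$$A_i(l)\ge A_i(j)/2\qquad(l\ge j\ge j_0).\tag{6}$$
In particular $A_1(j)\to\infty$.

*Step 2: inscribed balls.* Let $2^{-j}I_i(j)$ be the supremum of the radii of the balls contained in some set $h(B(x,2^{-j}))$ with $x\in B(x_i,1)$. Lemma 5(b) gives
$$I_i(j)\ge2^{-o(j)}A_i(j).\tag{7}$$

Call $j\ge j_0$ *good for $i$* if $A_i(j+J)\le4A_i(j)$, and *bad* otherwise. Suppose $j$ is good, and let $(x,y)$ realize $A_i(j)$. By (5), any points $x',y'\in\overline B(x,2\cdot2^{-j})$ with $d(x',y')\le2^{-j-J}$ satisfy
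$$d(hx',hy')\le8\cdot2^{-J}d(hx,hy).$$
Translate $x$ and $hx$ to $0$, and rescale the source by $2^j$ and the target by $1/d(hx,hy)$. Lemma 14 then gives
$$I_i(j)\ge A_i(j)/J\qquad\text{if $j$ is good for $i$.}\tag{8}$$

*Step 3: counting bad scales.* Put $\tilde A_i(j)=\max_{j_0\le l\le j}A_i(l)$. By (6), $\tilde A_i(j)\le2A_i(j)$. If $j$ is bad for $i$, then $\tilde A_i(j+J)>2\tilde A_i(j)$. Consider each residue class modulo $J$ separately. The number of scales in $[j_0,l-J]$ that are bad for $i$ is then at most
$$J\log_2(2A_i(l)/c).\tag{9}$$

*Step 4: squeezing at every large scale.* We claim that
$$\max\{I_1(j_1)I_2(j_2):\ j_1+j_2=K,\ j_1,j_2\ge j_0\}\longrightarrow\infty\qquad(K\to\infty).\tag{10}$$

Suppose first that $A_i(K-j_0)\ge2^{K/(100J)}$ for some $i$. Take $j_i=K-j_0$, and let the other index be $j_0$. By (7), the product is at least $2^{K/(100J)-o(K)}$.

Otherwise, (9) shows that each $i$ has at most $K/100+O(1)$ bad scales in $[K/3,2K/3]$. So for large $K$ this interval contains a scale $j_1$ that is good for $1$ and such that $j_2=K-j_1$ is good for $2$. By (8), the product is at least $cJ^{-2}A_1(j_1)$, which tends to infinity. This proves (10).

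Now take $Z_i'=\overline B(x_i,2)$ and $Z_i=h(Z_i')$. By (10), for any $\Lambda$, the map $h^{-1}$ satisfies $(*_K)$ for all large $K$. This contradicts Corollary 12. ∎

*Proof of Theorem 1.* Let $h$ be the boundary map of $F$. By Proposition 15, both $h$ and $h^{-1}$ are Lipschitz. By Pansu's theorem, $h$ is induced by an isometry $g$. Replacing $F$ by $g^{-1}F$, we may assume that $h$ is the identity.

Let $p=\gamma_x(t)$ with $t$ large, and choose $y$ with $(x|y)=t$. Lemma 5(b) gives $\big||Fp|-t\big|\le Cv(t)$. Lemma 5(a) puts $Fp$ within $Cv(t)$ of $\gamma_x$. Hence $d(Fp,p)=O(v(t))$. ∎

*Proof of Theorem 2.* A group with such an action is quasi-isometric to $X$.

Conversely, suppose $\Gamma$ is SBE to $X$. Then $\Gamma$ is hyperbolic. It acts continuously, properly and cocompactly by isometries on a proper geodesic space $Y$ [CCMT, Proposition 2.1]. Let $F:Y\to X$ be an SBE, with inverse $F'$ and boundary map $h$.

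For $\gamma\in\Gamma$, the map $h\gamma h^{-1}$ is the boundary map of the SBE $F\gamma F'$. By Theorem 1 it lies in $G$. The topology of $G$ is that of uniform convergence on $S$, so we obtain a continuous homomorphism $\Gamma\to G$.

The group $\Gamma$ acts properly and cocompactly on the triples of distinct points of $\partial Y$, hence on those of $S$. Projecting the third point onto the geodesic through the first two gives a proper, surjective, $G$-equivariant map from these triples to $X$. So $\Gamma$ acts properly and cocompactly on $X$. ∎

## References

- [CCMT] P.-E. Caprace, Y. Cornulier, N. Monod, R. Tessera, *Amenable hyperbolic groups*, J. Eur. Math. Soc. 17 (2015).
- [CI] R. Cleyton, S. Ivanov, *Curvature decomposition of $G_2$ manifolds*, arXiv:math/0702289.
- [C1] Y. Cornulier, *Dimension of asymptotic cones of Lie groups*, J. Topol. 1 (2008).
- [C2] Y. Cornulier, *Asymptotic cones of Lie groups and cone equivalences*, Illinois J. Math. 55 (2011).
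- [C3] Y. Cornulier, *On sublinear bilipschitz equivalence of groups*, Ann. Sci. Éc. Norm. Supér. 52 (2019).
- [CT] Y. Cornulier, R. Tessera, *Contracting automorphisms and $L^p$-cohomology in degree one*, arXiv:0908.2603.
- [G] I. Grayevsky, *Sublinear rigidity of lattices in semisimple Lie groups*.
- [GP] I. Grayevsky, G. Pallier, *Sublinear bilipschitz equivalence and the quasiisometric classification of solvable Lie groups*, arXiv:2410.05042.
- [KMX] B. Kleiner, S. Müller, X. Xie, *Pansu pullback and rigidity of mappings between Carnot groups*, arXiv:2004.09271.
- [K] B. Kostant, *Lie algebra cohomology and the generalized Borel–Weil theorem*, Ann. of Math. 74 (1961).
- [MN] C. B. Morrey, L. Nirenberg, *On the analyticity of the solutions of linear elliptic systems of partial differential equations*, Comm. Pure Appl. Math. 10 (1957).
- [O] OpenAI, *A modulus proof of Cannon's conjecture*, preprint, 2026.
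- [P1] G. Pallier, *Large-scale sublinearly Lipschitz geometry of hyperbolic spaces*, arXiv:1801.05163.
- [P2] G. Pallier, *Sublinear quasiconformality and the large-scale geometry of Heintze groups*, Conform. Geom. Dyn. 24 (2020).
- [P3] G. Pallier, *On the logarithmic coarse structures of Lie groups and hyperbolic spaces*, arXiv:2105.03955.
- [Pa1] P. Pansu, *Métriques de Carnot–Carathéodory et quasiisométries des espaces symétriques de rang un*, Ann. of Math. 129 (1989).
- [Pa2] P. Pansu, *Cohomologie $L^p$ et pincement*, Comment. Math. Helv. 83 (2008).
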